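\documentclass[11pt]{article}

\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{mathtools,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\setlist[enumerate]{leftmargin=2.2em,label=\textup{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\diag}{diag}
\newcommand{\T}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{A spectral Dirac theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a graph with sufficiently large minimum degree $\delta$ and Laplacian eigenvalues $0=\mu_1\le\mu_2\le\cdots\le\mu_n$ is Hamiltonian whenever $\mu_n\le 2\delta$ and $\mu_2\ge\delta^{1-c}$, where $c=10^{-6}$. In particular, for such $\delta$ the inequality $\mu_2/\mu_n\ge 1/2$ forces a Hamilton cycle, and the constant $1/2$ is best possible.
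\end{abstract}

\section{Introduction}

Throughout, $\Gamma=(V,E)$ is a finite simple graph with $n$ vertices and minimum degree $\delta$, and
\[
0=\mu_1\le\mu_2\le\cdots\le\mu_n
\]
are the eigenvalues of its Laplacian matrix $L(\Gamma)$. The \emph{toughness} $t(\Gamma)$ is the least ratio of the size of a vertex cut to the number of components that its removal leaves.

Chv\'atal \cite{Chvatal} introduced toughness in order to study Hamilton cycles: every Hamiltonian graph has $t(\Gamma)\ge1$. Eigenvalue bounds on toughness go back to Alon \cite{Alon} and Brouwer \cite{Brouwer}, and were sharpened by Gu \cite{Gu} and by Gu and Haemers \cite{GH}. Greaves and Zhu \cite{GZ} recently proved the bound
\begin{equation}\label{eq:haemers}
t(\Gamma)\ge\frac{\mu_2}{\mu_n-\delta}
\end{equation}
for connected graphs, which had been conjectured by Haemers. Since $\mu_2\le\delta$ for non-complete graphs \cite{Fiedler}, it shows that $t(\Gamma)\ge1$ as soon as $\mu_2/\mu_n\ge1/2$. This does not produce a Hamilton cycle, because no toughness below $9/4$ forces one \cite{BBV}.

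The known spectral conditions for Hamiltonicity of sparse graphs are far more restrictive. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} proved that all sufficiently strong expanders are Hamiltonian, which settled a conjecture of Krivelevich and Sudakov \cite{KS}; see \cite{DKLMPS} for a resilient version. Ma, Tang, Wang and Zheng \cite{MTWZ} deduced Gu's conjecture \cite{GH} that $\mu_2/\mu_n\ge1-1/C$ forces a Hamilton cycle, where $C$ is the large constant of \cite{DMMPS}. Weaker expansion has been handled by Brada\v{c} and Janzer \cite{BJ} and by M\"uyesser \cite{Muyesser}, for regular graphs whose degree is at least a power of $\log n$.

We determine the exact threshold for graphs of large minimum degree. Dirac's theorem \cite{Dirac} says that $\delta\ge n/2$ forces a Hamilton cycle, and one always has $\mu_n\le n$. Our main theorem says that, under mild expansion, $n$ may be replaced by $\mu_n$.

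\begin{theorem}\label{thm:main}
Let $c=10^{-6}$. There is a constant $\delta_0$ such that every graph with minimum degree $\delta\ge\delta_0$ satisfying
\[
\delta\ge\frac{\mu_n}{2}\qquad\text{and}\qquad\mu_2\ge\delta^{1-c}
\]
is Hamiltonian.
\end{theorem}

No regularity is assumed, and $\delta_0$ does not depend on $n$. Since $\mu_2\le\delta<\mu_n$ for non-complete graphs with $\delta\ge1$, we obtain the following after increasing $\delta_0$ if necessary.

\begin{corollary}\label{cor:half}
Let $\Gamma$ have minimum degree $\delta\ge\delta_0$. Then $\Gamma$ is Hamiltonian if
\begin{enumerate}
\item $\mu_2/\mu_n\ge1/2$; or, more generally, if
\item $\mu_2/(\mu_n-\delta)\ge1$ and $\mu_2\ge\delta^{1-c}$.
\end{enumerate}
\end{corollary}

Part (i) gives the optimal constant in Gu's conjecture for large minimum degree. Part (ii) says that, in this range, $\Gamma$ is Hamiltonian whenever \eqref{eq:haemers} certifies that it is $1$-tough. For regular graphs the condition $\delta\ge\mu_n/2$ is automatic, so Theorem~\ref{thm:main} also contains the folklore conjecture on mild expanders recorded in \cite[Conjecture 1.1]{Muyesser}.

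The thresholds are sharp. The graph $K_{m,m+1}$ is not Hamiltonian, and it has $\delta=\mu_2=m$ and $\mu_n=2m+1$. Thus $\mu_n\le2\delta$ cannot be relaxed even to $\mu_n\le2\delta+1$, and the constants $1/2$ and $1$ in Corollary~\ref{cor:half} cannot be lowered. Regular graphs with a cut vertex show that some lower bound on $\mu_2$ is needed. The Petersen graph, for which $\mu_2/(\mu_n-\delta)=1$, shows that part (ii) can fail for small $\delta$ if its second condition is omitted. We do not know whether part (i) holds for all $\delta\ge2$, or whether $\delta^{1-c}$ can be replaced by a constant. We have not tried to optimise $c$.

The proof uses the absorption method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. The structures used in \cite{DMMPS,Muyesser} to join paths into a cycle need polylogarithmically many vertices per path. Ours uses a number of vertices per path that is bounded in terms of $\delta$. It roughly halves the number of paths at each of a sequence of shrinking levels, a recursion modelled on Pippenger's superconcentrators \cite{Pippenger}. It is embedded by the online matching technique of Feldman, Friedman and Pippenger \cite{FFP,FP}, with deletions as in \cite{DKN}. Its last level is a variant of the zigzag absorbers of K\"uhn and Osthus \cite{KO}. Inheritance of a spectral gap by random vertex sets was used for Hamiltonicity in \cite{FHMV,Muyesser}; we need a version that is valid for bounded degree.

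In Section~\ref{sec:weights}, we turn the spectral hypotheses into an expanding doubly stochastic weighting. In Section~\ref{sec:reservoir}, we set aside a reservoir of vertices, and in Section~\ref{sec:absorb} we build the absorbing structure inside it. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Regular weightings}\label{sec:weights}

Let $\chi(X)$ be the characteristic vector of $X\subseteq V$. For a matrix $M$ indexed by $V$, put $M(X,Y)=\chi(X)^\T M\chi(Y)$, and write $e(X,Y)$ for this quantity when $M$ is the adjacency matrix. A \emph{weighting} is a symmetric non-negative matrix whose non-zero entries lie on edges of $\Gamma$. We use two standard facts \cite{BH}: the maximum degree is at most $\mu_n$, and $e(U,V\setminus U)\ge\mu_2|U|/2$ whenever $|U|\le n/2$.

\begin{lemma}\label{lem:key}
Suppose that $\mu_n\le2\delta$. If $V$ is the disjoint union of $S$, $T$ and $R$, then
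\[
e(S,R)\le2\delta(|S|-|T|)+4e(T,V\setminus S).
\]
\end{lemma}

\begin{proof}
For $x=\chi(S)-\chi(T)$ we have
\[
4e(S,T)+e(S,R)\le x^\T L(\Gamma)x\le2\delta(|S|+|T|).
\]
Now substitute $e(S,T)\ge\delta|T|-e(T,V\setminus S)$.
\end{proof}

The next lemma is the only further use we make of the eigenvalue hypotheses, apart from the bound $2\delta$ on the maximum degree.

\begin{lemma}\label{lem:weights}
Suppose that $\delta\ge1$, $\mu_n\le2\delta$ and $\mu_2\ge\theta\delta$, where $0<\theta\le1$. Then $\Gamma$ has a doubly stochastic weighting $P$ with entries at most $4/\delta$ such that
\[
P(U,V\setminus U)\ge\theta^2|U|/576\qquad\text{whenever }|U|\le n/2.
\]
\end{lemma}

\begin{proof}
Consider the weightings $w$ with entries at most $1$ and all row sums equal to $\delta/4$. By the max-flow min-cut theorem and symmetrisation, such a weighting exists provided that
\[
\tfrac{\delta}{4}(|T|-|S|)\le e(T,V\setminus S)\qquad\text{for all }S,T\subseteq V.
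\]
Deleting $S\cap T$ from both sets preserves the left-hand side and does not increase the right-hand side. So the condition follows from Lemma~\ref{lem:key}.

Let $\beta=\theta/64$, and choose $w$ to maximise $\sum_{uv\in E}\min\{w_{uv},\beta\}$. By linear programming duality, there are real numbers $y_v$ such that, for each edge $uv$, the value $w_{uv}$ maximises $\min\{z,\beta\}+(y_u+y_v)z$ over $z\in[0,1]$. Hence
\begin{align*}
y_u+y_v>0&\ \Rightarrow\ w_{uv}=1, & y_u+y_v<0&\ \Rightarrow\ w_{uv}\le\beta,\\
y_u+y_v>-1&\ \Rightarrow\ w_{uv}\ge\beta, & y_u+y_v<-1&\ \Rightarrow\ w_{uv}=0.
\end{align*}
Let $y^*=\max_v|y_v|$. If $y^*<1/2$, put $S=T=\emptyset$. Otherwise put $S=\{v:y_v=-y^*\}$ and $T=\{v:y_v=y^*\}$. In both cases, edges from $T$ to $V\setminus S$ have weight $1$, and edges from $S$ to $V\setminus T$ have weight at most $\beta$.

Given $U\subseteq V$, let $S'=S\cap U$, $T'=T\cap U$ and $R'=V\setminus(S'\cup T')$. The row sums give
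\begin{align*}
\tfrac{\delta}{4}(|S'|-|T'|)&=w(S',V\setminus T')-w(T',V\setminus S')\\
&\le w(S',V\setminus T)+e(S',T\setminus U)-e(T',V\setminus S).
\end{align*}
Applying Lemma~\ref{lem:key} to $S',T',R'$, we obtain
\begin{equation}\label{eq:local}
e(S',R')+4e(T',V\setminus S)\le8w(S',V\setminus T)+8e(S',T\setminus U)+4e(T',S\setminus U).
\end{equation}

We claim that every edge not contained in $S$ has weight at least $\beta$. This is immediate if $y^*\le1/2$. If $y^*>1/2$, then the edges inside $S$ have weight $0$, so for $U=V$ the right-hand side of \eqref{eq:local} is at most $8\beta e(S,R')$. It follows that $e(S,R')=e(T,V\setminus S)=0$. As $\Gamma$ is connected, $V=S\cup T$, and every edge $uv$ not contained in $S$ has $y_u+y_v=0$. This proves the claim.

Finally, let $|U|\le n/2$, and let $b$ count the edges that leave $U$ and are not contained in $S$. By \eqref{eq:local}, we have $e(S',S\setminus U)\le16\beta\delta|U|+8b$. Thus
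\[
\theta\delta|U|/2\le e(U,V\setminus U)\le9b+\theta\delta|U|/4,
\]
so $b\ge\theta\delta|U|/36$. The weighting $P=4w/\delta$ has the required properties.
\end{proof}

\section{The reservoir}\label{sec:reservoir}

From now on, $\Gamma$ satisfies the hypotheses of Theorem~\ref{thm:main} and $\delta$ is sufficiently large. All implied constants are absolute. Note that $n>\delta$ and that the maximum degree is at most $2\delta$. Set
\[
\gamma=\delta^{-3c},\quad\sigma=\frac{\gamma^2}{100},\quad p=\gamma^{10},\quad q=p^{30},\quad\Lambda=\lceil q^{-2}\rceil,\quad\eps=\Lambda^{-10},
\]
so that $\eps\ge\delta^{-1/50}$. We write $\|\cdot\|$ for the Euclidean and operator norms.

We begin with a sampling lemma. Its proof uses the Lov\'asz local lemma in the following form \cite{HSS}. Consider events $\mathcal B$ determined by independent random variables, and write $\mathcal B\sim\mathcal B'$ if two events share a variable. Suppose that there are numbers $x_{\mathcal B}\in[0,1)$ with $\Pr(\mathcal B)\le x_{\mathcal B}\prod_{\mathcal B'\sim\mathcal B}(1-x_{\mathcal B'})$. Then with positive probability no $\mathcal B$ occurs, and conditionally on this, any event $\mathcal E$ has probability at most $\Pr(\mathcal E)\prod_{\mathcal B\sim\mathcal E}(1-x_{\mathcal B})^{-1}$.

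We also need a lemma of Bilu and Linial \cite[Lemma 3.3]{BL}. Let $H$ be a real symmetric matrix whose rows have $\ell_1$-norm at most $1$, and let $0<\alpha\le1/2$. If the diagonal entries of $H$ have absolute value at most $\alpha$, and $|H(S,T)|\le\alpha\sqrt{|S||T|}$ for all disjoint $S,T$, then $\|H\|=O(\alpha\log(1/\alpha))$.

\begin{lemma}\label{lem:sample}
Fix at most three weightings with entries at most $16/\delta$. Colour the vertices independently using at most $1/\eps$ colours, with distributions that may depend on the vertex. There is an event $\mathcal G$ of positive probability with the following properties.
\begin{enumerate}
\item On $\mathcal G$, for each of the weightings $M$ and each colour class $R$, the vector $\xi=\chi(R)-\mathbb E\chi(R)$ satisfies $\|M\xi\|_\infty\le\eps$ and $\|M\diag(\xi)M\|\le\eps$.
\item Conditioning on $\mathcal G$ changes the probability of an event determined by the colours of four vertices by at most $\eps$.
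\end{enumerate}
\end{lemma}

\begin{proof}
Divide the weightings by $32$, so that their row sums are at most $1$ and their entries are at most $1/\delta$. It suffices to prove (i) with $o(\eps)$ in place of $\eps$. Put $\Phi(f,g)=\sum_v\xi_vf_vg_v$, and for $S\subseteq V$ let $f^S$ be the entrywise minimum of $1$ and $\sqrt\delta\,M\chi(S)$. Let $\Gamma^2$ be the graph joining vertices at distance at most $2$. For each weighting and each colour, consider the following bad events:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|(M\xi)_v|>\eps^3$, where $v\in V$; here we put $j=1$;
\item $|\Phi(f^S,f^T)|>\eps^3j\sqrt\delta$, where $S\cup T$ is connected in $\Gamma^2$ and has size $j$.
\end{enumerate}
Each depends on at most $2\delta j$ colours. Since $\sum_vf^S_v\le j\sqrt\delta$, Hoeffding's inequality shows that each has probability at most $2\exp(-j\delta^{1/3})$. A vertex lies in $S\cup T$ for at most $(12e\delta^2)^j$ of the pairs in (b) with a given $j$. So, if $x_{\mathcal B}=e^j\Pr(\mathcal B)$, then the sum of $x_{\mathcal B}$ over the bad events depending on any one vertex is at most $\delta^{-2}$. The local lemma applies, and the event $\mathcal G$ that no bad event occurs satisfies (ii).

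Suppose that $\mathcal G$ holds. Different components of $S\cup T$ in $\Gamma^2$ have disjoint neighbourhoods in $\Gamma$. Hence $|\Phi(f^S,f^T)|\le\eps^3\sqrt\delta(|S|+|T|)$ for all $S$ and $T$.

Let $S_0$ contain each element of $S$ independently with probability $\delta^{-1/2}$. The expectation of $\|\sqrt\delta M\chi(S_0)-M\chi(S)\|^2$ is at most $|S|/\sqrt\delta$, as is that of $|S_0|$. The entries of $M\chi(S)$ lie in $[0,1]$, so for some $S_0$ we have
\[
|S_0|\le3|S|/\sqrt\delta\qquad\text{and}\qquad\|f^{S_0}-M\chi(S)\|^2\le3|S|/\sqrt\delta.
\]
Choose $T_0$ similarly, and put $H=M\diag(\xi)M$. By the Cauchy--Schwarz inequality,
\[
|H(S,T)|\le|\Phi(f^{S_0},f^{T_0})|+O\bigl(\delta^{-1/4}\sqrt{|S||T|}\bigr)\le4\eps^3(|S|+|T|).
\]
Also $|H(S,T)|\le\min\{|S|,|T|\}$. Taking the geometric mean gives $|H(S,T)|\le3\eps^{3/2}\sqrt{|S||T|}$. The diagonal entries of $H$ have absolute value at most $1/\delta$, so the lemma of Bilu and Linial gives $\|H\|=o(\eps)$.
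\end{proof}

Fix $P$ as in Lemma~\ref{lem:weights}, with $\theta=\delta^{-c}$. Choose a partition of $V$ into \emph{sides} $A$ and $B$ that maximises $P(A,B)$, with $|A|\le|B|$. Let $W$ be the part of $P$ on the edges between the sides. Moving every vertex of a set $U$ to the other side does not increase $P(A,B)$, so $W(U,V\setminus U)\ge P(U,V\setminus U)/2$. Therefore the row sums $r_v$ of $W$ lie in $[1/2,1]$, and
\begin{equation}\label{eq:cross}
W(U,V\setminus U)\ge\gamma|U|/2\qquad\text{whenever }|U|\le n/2.
\end{equation}
Let $D=\diag(r)$ and $\nu=W(A,B)$, so that $n/4\le\nu\le n/2$. Let $J'$ be the adjacency matrix of the complete bipartite graph with parts $A$ and $B$, and put
\[
K=D^{-1}WD^{-1},\qquad K_0=K-J'/\nu.
\]
The entries of $K$ are at most $16/\delta$, its row sums are at most $2$, and $Kr$ is the all-ones vector. By \eqref{eq:cross} and Cheeger's inequality \cite{LP}, the second largest eigenvalue of $D^{-1/2}WD^{-1/2}$ is at most $1-\gamma^2/8$. The spectrum of this matrix is symmetric, so
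\begin{equation}\label{eq:gap}
\|D^{1/2}K_0D^{1/2}\|\le1-12\sigma.
\end{equation}

We now choose disjoint random \emph{classes} of vertices. A class of \emph{rate} $\pi$ receives $v$ with probability $\pi r_v$, different vertices being treated independently. The rate of a union of classes is the sum of their rates.

Let $s=O(\gamma^{-2})$ be the least odd integer with $(1+\sigma)^{s-1}\ge10$. A \emph{system} of rate $\pi$ consists of
\begin{enumerate}[label=\textup{(\alph*)}]
\item a set of \emph{roots}, which is a union of classes of total rate at most $\pi$;
\item classes $R_1,\dots,R_s$, where $R_i$ has rate $\max\{10\pi(1+\sigma)^{1-i},\pi\}$;
\item a class $Q$ of rate $\pi$.
\end{enumerate}
We use two systems. The first has rate $p$, and its roots form three classes: $R_*$, of rate $p/2$, and $Y_+$ and $Y_-$, each of rate $q$. The vertices of $Y_+\cup Y_-$ are called \emph{sockets}. The roots of the second system are all the vertices of the first system, and its rate is the total rate of the first system. The union $\mathcal R$ of all classes is the \emph{reservoir}. Its rate is $\eta=O(s^2p)=O(\gamma^6)$.

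\begin{lemma}\label{lem:reservoir}
The classes can be chosen so that the following hold for all unions of classes $R$ and $R'$, with positive rates $\pi$ and $\pi'$.
\begin{enumerate}
\item $K(\{v\},R)=(1\pm\sqrt\eps)\pi$ for every $v$, and $R$ has $(1\pm\sqrt\eps)\pi\nu$ vertices on each side.
\item The submatrix of $K_0$ with rows $R$ and columns $R'$ has norm at most $(1-10\sigma)\sqrt{\pi\pi'}$.
\item Every $X\subseteq R$ is joined by edges of $W$ to at least
\[
\min\{(1+\sigma)^2(\pi'/\pi)|X|,\ \sigma\pi'\nu\}
\]
vertices of $R'$.
\item $P(\{v\},\mathcal R)\le2\eta$ for every $v$, and $P(\mathcal R\cap X,X)\le10\eta P(X,X)$ for $X\in\{A,B\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sample} to $K$ and $P$. Given $\mathcal G$, each vertex lies in $\mathcal R$ with probability at most $2\eta$. By Markov's inequality, some outcome in $\mathcal G$ satisfies the second part of (iv). Fix such an outcome.

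There are $O(s)$ classes, so the bounds in Lemma~\ref{lem:sample}(i) hold for their unions with $O(s\eps)$ in place of $\eps$. This gives the first parts of (i) and (iv). The second part of (i) follows from $|R\cap A|=\sum_{v\in B}r_vK(\{v\},R)$ and its analogue for $B$.

Put $D_R=\diag(\chi(R))$ and $\Xi=D_R-\pi D$. The estimates just used show that $K\Xi K$, $K\Xi J'/\nu$ and $J'\Xi J'/\nu^2$ all have norm $O(s\eps)$. Hence so does $K_0\Xi K_0$. Using this first for $R$ and then for $R'$, we get
\[
\|D_RK_0D_{R'}\|^2\le\pi\|D^{1/2}K_0D_{R'}\|^2+O(s\eps)\le\pi\pi'\|D^{1/2}K_0D^{1/2}\|^2+O(s\eps).
\]
Since $\pi,\pi'\ge q$, part (ii) follows from \eqref{eq:gap}.

Let $Y$ be the set of neighbours counted in (iii). Then
\[
(1-\sqrt\eps)\pi'|X|\le K(X,Y)\le|X||Y|/\nu+(1-10\sigma)\sqrt{\pi\pi'|X||Y|}.
\]
If $|Y|\le\sigma\pi'\nu$, this rearranges to $|Y|\ge(1+\sigma)^2(\pi'/\pi)|X|$.
\end{proof}

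The next lemma is essentially from \cite{FFP}. We include its short proof.

\begin{lemma}\label{lem:online}
Consider a bipartite graph in which $|N(X)|\ge(1+\sigma)|X|$ for every set $X$ of at most $2k$ left vertices. Call a matching \emph{good} if every set $X$ of at most $2k$ unmatched left vertices has at least $|X|$ unmatched neighbours. The empty matching is good, and deleting an edge from a good matching leaves a good matching. A good matching with fewer than $\sigma k$ edges can be extended by one edge to a good matching covering any given unmatched left vertex $v$.
\end{lemma}

\begin{proof}
The first two claims are immediate. For the last, call a set $X$ of at most $2k$ unmatched left vertices \emph{tight} if $v\notin X$ and $X$ has exactly $|X|$ unmatched neighbours. A tight set has size at most $k$. By submodularity, the union of two tight sets is tight, so some tight set $X^*$ contains all the others. Goodness, applied to $X^*\cup\{v\}$, gives an unmatched neighbour of $v$ outside $N(X^*)$. Match $v$ to this vertex.
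\end{proof}

From here until the end of Section~\ref{sec:absorb}, every edge that we add is an edge of $W$. Consider one of the two systems. An \emph{arm} at $v$ is a path $vv_1\cdots v_s$ with $v_i\in R_i$; the vertex $v_s$ is its \emph{child}. As $s$ is odd, $v$ and its child lie on opposite sides. We maintain a collection of arms in which the sets $\{v_1,\dots,v_s\}$ are pairwise disjoint. Each arm starts at a \emph{hub}, meaning a root or the child of another arm.

Apply Lemma~\ref{lem:online}, with $k=\lfloor\sigma p\nu/4\rfloor$, between $R_i$ and $R_{i+1}$ for each $i<s$. Apply it also with five copies of each root and of each vertex of $R_s$ on the left, and with $R_1$ on the right. The hypothesis holds by Lemma~\ref{lem:reservoir}(iii) and the choice of rates. Since $\sigma k\ge p^2n$, we may perform the following operations in any order, as long as there are fewer than $p^2n$ arms:
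\begin{quote}
add an arm at any hub that has fewer than five arms;\\
delete any arm whose child has no arms.
\end{quote}

A \emph{fan} of height $h$ at a hub $v$ is a tree of new arms, rooted at $v$ and $2h$ arms deep. Each of its non-leaf hubs on the side of $v$ has two arms in the fan, and each of its hubs on the other side has one. A fan has $2^h$ leaves, all on the side of $v$, and fewer than $4\cdot2^h$ arms. A \emph{connector} is a path between two hubs whose interior lies in $Q$.

Apart from the temporary fans in the next proof, we shall never have more than $p^{10}n$ vertices in use. This is checked in Lemma~\ref{lem:absorber}.

\begin{lemma}\label{lem:connect}
Let $X\subseteq A$ and $Y\subseteq B$ be sets of at most $m\le p^4n$ hubs of one system, each hub having at most three arms. We can add either of the following.
\begin{enumerate}
\item If $|X|=|Y|=m$, one path from $X$ to $Y$, whose length modulo $4$ may be prescribed to be $1$ or $3$.
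\item At most $2p^{-7}m$ paths from $X$ to $Y$, all of the same length, such that any two subsets of $X$ and of $Y$, each of size at least $m/100$, are joined by one of them.
\end{enumerate}
Each path has length at most $p^{-1}\log(n/m)$. It runs down a fan at its first vertex, along a connector, and up a fan at its last vertex. The fans are disjoint and of equal height, and the connectors are internally disjoint. Only the vertices on the paths are kept.
\end{lemma}

\begin{proof}
Let $\pi$ be the rate of the system. Let $\ell$ be one of the two smallest odd integers with $(1-10\sigma)^\ell\le p^{10}$, so that $\ell=O(\gamma^{-2}\log(1/p))$. Consider the walks of length $\ell$ from $R_s\cap A$ to $R_s\cap B$ with interior in $Q$. Weight each walk by the product of the entries of $K/\pi$ along it. These weights are summed by a product $M_1\cdots M_\ell$ of submatrices of $K/\pi$.

Write $J$ for an all-ones matrix of the appropriate size. By Lemma~\ref{lem:reservoir}, each $M_i$ has row and column sums $1\pm\sqrt\eps$, and $M_i=J/(\pi\nu)+E_i$ with $\|E_i\|\le1-10\sigma$. In particular, $\|M_i\|\le1+\sqrt\eps$, and $E_i$ and $E_i^\T$ shrink the all-ones vector by a factor $O(\sqrt\eps)$. Induction on the number of factors gives
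\[
\|M_1\cdots M_\ell-J/(\pi\nu)\|\le(1-10\sigma)^\ell+O(\ell\sqrt\eps)\le2p^{10}.
\]
So the walks between two given sets of at least $p^3n$ vertices have weight at least $(p^6-2p^{10})n$. All walks together have weight at most $n$. The walks that repeat a vertex have weight $O(\ell^2n/(p\delta))$, and those through a used vertex of $Q$ have weight at most $2\ell p^{10}n$. Hence a walk chosen with probability proportional to its weight is, with probability at least $p^7$, a path between the two given sets that avoids the used vertices of $Q$.

Grow a fan of height $h$ at every hub in $X\cup Y$, where $h$ is maximal with $2^hm\le p^2n/50$. Any $m/100$ of these fans have at least $p^3n$ leaves in total. For (i), choose one connector between the two sets of leaves. The resulting path has length $4hs+\ell$, and we choose $\ell$ to obtain the required residue.

For (ii), there are at most $4^m$ pairs of subsets to be joined. By averaging, some new connector joins at least a proportion $p^7$ of the pairs not yet joined. After at most $2p^{-7}m$ such steps, all pairs are joined. In both cases, we finish by deleting the arms that lie on none of the paths.
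\end{proof}

\section{Absorbing many paths}\label{sec:absorb}

A \emph{linear forest} is a union of vertex-disjoint paths. Every path has two \emph{ends}, which coincide if it has only one vertex. A linear forest is \emph{balanced} if it has as many ends in $A$ as in $B$. A \emph{fresh root} is a vertex of $R_*$ that has not been used before.

A \emph{network} is a collection of disjoint edges in the first system, called \emph{slots}, each of which is assigned a \emph{height}. A \emph{route} is a path
\[
a\,y_1x_1\,y_2x_2\cdots y_kx_k,
\]
possibly followed by one further vertex $b\in B$. Here the $x_jy_j$ are slots of strictly increasing height, $a,x_j\in A$ and $y_j\in B$, and the vertices $a$ and $b$ lie outside the network.

For each height, we use the second system to build a \emph{thread}. This is a directed path that starts at a fresh root in $B$, traverses every slot of that height from $A$ to $B$, and ends at a fresh root in $A$. To build it, start with the $N$ slots of that height as separate paths. While there are $k\ge2$ paths, apply Lemma~\ref{lem:connect}(i) to the ends in $A$ of $\lfloor k/2\rfloor$ of them and the ends in $B$ of $\lfloor k/2\rfloor$ others. Finally, apply it twice more to attach the two fresh roots. Provided that $N\le p^4n$, the number of vertices used is
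\begin{equation}\label{eq:thread}
O\Bigl(p^{-1}\sum_{k=1}^N\log(n/k)\Bigr)=O\bigl(p^{-1}N\log(n/N)\bigr).
\end{equation}
Every thread has equally many vertices on the two sides.

To \emph{switch} along a family of disjoint routes, delete their slots from the threads and add their other edges, directed from $A$ to $B$. Every added edge between two threads increases the height, so no directed cycle arises. The result is therefore a family of disjoint directed paths that covers the threads. These paths start at the first vertices of the threads and of the routes, and finish at the last vertices of the threads and of the routes.

Let $F$ be a linear forest disjoint from the threads, and suppose that the routes start at ends of $F$. The union of $F$ with the switched threads is again a linear forest in each of the following situations.
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=3em]
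\item Every route finishes inside the network. Then each new path meets $F$ at most in its first vertex.
\item Every route finishes at an end of $F$, and each path of $F$ meets the routes in at most one vertex.
\end{enumerate}
In (S1), each route moves an end of $F$ to the last vertex of the route. In (S2), each route removes one end from each side. In both cases, each thread contributes one further end on each side. Thus switching preserves balance. All of this also applies with $A$ and $B$ exchanged.

A set of \emph{ports of order $m$} consists of $m$ hubs of the first system on each side, none of which yet has an arm in that system. Put $m_0=\lceil10qn\rceil$. The next lemma is the recursive step.

\begin{lemma}\label{lem:level}
Let $I$ be a set of ports of order $m$, where $n^{1/4}\le m\le m_0$, and let $m'=\lceil0.7m\rceil$. We can construct threads on a set $Z'$ of $O(p^{-9}m\log^2(n/m))$ new vertices, and a set $I'$ of ports of order $m'$, with the following property. Let $F$ be a balanced linear forest disjoint from $Z'$, with at most $m/5$ paths, whose ends are distinct and lie in $I$. Then there is a balanced linear forest on $V(F)\cup Z'$, with at most $m'/5$ paths, whose ends are distinct and lie in $I'$.
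\end{lemma}

\begin{proof}
We build three networks.

\emph{The merging network.} Apply Lemma~\ref{lem:connect}(ii) to $I\cap A$ and $I\cap B$. Pair the interior vertices of each resulting path consecutively into slots. This pairing is consistent where two paths overlap, because fans at vertices of $A$ branch only in $A$, and fans at vertices of $B$ branch only in $B$. All the paths have the same length, so we may define the height of a slot to be its position on any path through it. The paths are then routes. Routes with distinct first vertices and distinct last vertices are disjoint.

\emph{The concentrators.} Let $Y\subseteq B$ be a set of $\lfloor0.6m\rfloor$ fresh roots, and apply Lemma~\ref{lem:connect}(ii) to $I\cap A$ and $Y$. At every vertex of $Y$ that is reached, add one more arm, and extend the paths along it. Its child lies in $A$, and we put it in $I'$. Define slots and heights as before, the last slot of each extended path now containing its last vertex.

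For $X\subseteq I\cap A$, let $N(X)\subseteq Y$ be the set reached from $X$. If $|X|\ge m/100$, then $|N(X)|>m/2$. Choose $X_0$ to maximise $|X_0|-|N(X_0)|$ subject to $|X_0|\le m/2$. Then $|X_0|<m/100$. Moreover, every $X$ disjoint from $X_0$ with $|X|\le m/5$ satisfies
\[
|N(X)|\ge|N(X\cup X_0)|-|N(X_0)|\ge|X|.
\]
Give each vertex of $X_0$ a private route in this network, consisting of two consecutive new arms, and put its last vertex in $I'$. By Hall's theorem, any set of at most $m/5$ vertices of $I\cap A$ can now be sent into $I'$ along disjoint routes. No hub has received more than five arms. Build a second concentrator in the same way for $I\cap B$, with the sides exchanged.

Each of the three networks has $O(p^{-1}\log(n/m))$ heights, and $O(p^{-7}m)$ slots of each height. Build their threads, and let $Z'$ be the set of vertices on them. The bound on $|Z'|$ follows from \eqref{eq:thread}. There are fewer than $m/100$ threads, and we put their ends in $I'$. So far $I'$ has at most $0.62m$ vertices on each side. Pad it with fresh roots to order $m'$; these extra ports will never occur as ends.

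Now let $F$ have $k\le m/5$ paths. Since $F$ is balanced, it has as many paths with both ends in $A$ as with both ends in $B$. Hence we can select $\lfloor k/2\rfloor$ ends on each side, all belonging to different paths. Take a maximal family of disjoint routes between the selected ends in the merging network. It has at least $\lfloor k/2\rfloor-m/100$ members. Switch along it, using (S2). Then use (S1) in the two concentrators to move the remaining ends in $I$ to $I'$. The resulting linear forest is balanced, and its number of paths is at most
\[
k/2+1+m/100+m/100\le m'/5.\qedhere
\]
\end{proof}

Once there are few ports, we can afford to join every pair of them.

\begin{lemma}\label{lem:last}
Let $I$ be a set of ports of order $m\le n^{1/4}$. We can construct a cycle $C$ on $O(p^{-2}n^{1/2}\log^2n)$ new vertices with the following property. If $F$ is a non-empty balanced linear forest disjoint from $C$, whose ends are distinct and lie in $I$, then $\Gamma$ has a cycle with vertex set $V(F)\cup V(C)$.
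\end{lemma}

\begin{proof}
At each port, grow a fan of even height $h$ with $2m\le2^h\le8m$. For each $a\in I\cap A$ and $b\in I\cap B$, use Lemma~\ref{lem:connect}(i) to add two paths from leaves of the fan at $a$ to leaves of the fan at $b$. Use different leaves each time, and make the lengths of the two paths $1$ and $3$ modulo $4$.

Call each fan without its root, and the interior of each added path, a \emph{block}. Pair the vertices of each block into slots as in Lemma~\ref{lem:level}. There are two paths from $a$ to $b$, which we again call routes, and each passes through three blocks. Each meets an even number $hs$ of slots in its first block and in its last. In the middle block, one meets an even number of slots and the other an odd number.

Using Lemma~\ref{lem:connect}(i) in the second system, join all the slots into a directed cycle $C$ that traverses each slot from $A$ to $B$. Make the slots of each block consecutive on $C$, ordered so that every route meets them in increasing order. There are $O(p^{-1}m^2\log n)$ slots, which gives the bound on the size of $C$.

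Suppose that a route meets the slots $x_1y_1,\dots,x_ky_k$ of a block, and that the segment of $C$ containing this block runs from $u$ to $v$. Switching deletes these slots, adds the edges $x_jy_{j+1}$, and makes the route enter at $y_1$ and leave at $x_k$. The segment splits into two interleaved paths. If $k$ is even, they run from $u$ to $v$ and from $y_1$ to $x_k$. If $k$ is odd, they run from $u$ to $x_k$ and from $y_1$ to $v$.

Consequently, switching along the even route from $a$ to $b$ produces a path from $a$ to $b$ and a shorter cycle, which still contains the segments of all other blocks. Switching along the odd route turns the whole cycle into a path from $a$ to $b$.

As long as $F$ has two or more paths, balance provides ends $a\in A$ and $b\in B$ on different paths. Join them by the even route. When a single path remains, its ends lie on opposite sides, and we close it by the odd route. No block is used twice, since each end is used only once.
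\end{proof}

\begin{lemma}\label{lem:absorber}
There is a set $Z\subseteq\mathcal R$ that contains all the sockets, satisfies $|Z\cap A|=|Z\cap B|$, and has the following property. If $\Gamma-Z$ has a balanced spanning linear forest whose ends can be joined to distinct sockets by edges of $W$, then $\Gamma$ is Hamiltonian.
\end{lemma}

\begin{proof}
There are at most $3qn$ sockets. Add one arm at each socket in $B$, and pair its $s+1$ vertices consecutively into slots of heights $1,\dots,(s+1)/2$. Build the threads of this network. Do the same for the sockets in $A$, with the sides exchanged. Let $I_0$ consist of the children of these arms and the ends of the threads, padded with fresh roots to order $m_0$.

Starting from $I_0$, apply Lemma~\ref{lem:level} repeatedly until the order is at most $n^{1/4}$, and then apply Lemma~\ref{lem:last}. Let $Z$ be the set of vertices on all the threads and on the final cycle. It has equally many vertices on the two sides. The orders decrease geometrically, so the total number of vertices used is
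\[
O\bigl(p^{-9}qn\log^2(1/q)\bigr)+O\bigl(p^{-2}n^{1/2}\log^2n\bigr)\le p^{10}n.
\]
In particular, we never run out of fresh roots, and all applications of Lemma~\ref{lem:connect} are valid.

Let $F$ be a linear forest as in the statement. It has at most $3qn/2$ paths. Each end of $F$, followed by the arm at its socket, is a route in one of the two initial networks. Switch along these routes using (S1), treating the two ends of a one-vertex path as separate copies of that vertex. This gives a balanced linear forest with at most $m_0/5$ paths, whose ends are distinct and lie in $I_0$. The successive levels and the final cycle turn it into a Hamilton cycle.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $Z$ be given by Lemma~\ref{lem:absorber}, and put $V'=V\setminus Z$, $A'=A\setminus Z$ and $B'=B\setminus Z$. To prove Theorem~\ref{thm:main}, we must find the linear forest required by that lemma. Since $P$ is doubly stochastic and $|Z\cap A|=|Z\cap B|$, we have
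\begin{equation}\label{eq:k}
k:=|B'|-|A'|=|B|-|A|=P(B,B)-P(A,A)\ge0.
\end{equation}

First, we restore the row sums of $P$ after the deletion of $Z$. Restrict $P$ to $V'$. For $X\in\{A,B\}$, rescale the weights inside $X\setminus Z$ so that their total is again $P(X,X)$. By Lemma~\ref{lem:reservoir}(iv), the scaling factors lie in $[1,1+40\eta]$, and the row sum at each $v\in V'$ becomes $1-b_v$ with $|b_v|\le40\eta$. By \eqref{eq:k}, we have $\sum_{v\in A'}b_v=\sum_{v\in B'}b_v$. By \eqref{eq:cross} and Lemma~\ref{lem:reservoir}(iv), every $U\subseteq V'$ with $|U|\le|V'|/2$ satisfies
\[
W(U,V'\setminus U)\ge(\gamma/2-2\eta)|U|\ge80\eta|U|.
\]
So, by the max-flow min-cut theorem, there is a flow with supplies $b_v$ on $A'$ and $-b_v$ on $B'$, in which each edge $uv$ carries at most $W_{uv}/2$ in either direction. To the weight of each edge between $A'$ and $B'$, add its signed flow from $A'$ to $B'$.

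We obtain a doubly stochastic weighting $P'$ of $\Gamma-Z$ with entries at most $8/\delta$. In each row, the edges between the sides carry weight at least $1/5$. The totals $\omega_A=P'(A',A')$ and $\omega_B=P'(B',B')$ satisfy $\omega_B-\omega_A=k$. We extend $P'$ by zeros to a weighting of $\Gamma$.

Next, we arrange the vertices in layers. Give each vertex an independent uniform label $h(v)\in\mathbb Z/\Lambda\mathbb Z$. Apply Lemma~\ref{lem:sample} to three weightings: the part of $P'$ between the sides, the part of $P'$ inside the sides, and $K$. For $u,v\in V'$, put
\[
f_{uv}=\begin{cases}\Lambda P'_{uv}&\text{if }h(v)=h(u)+1,\\0&\text{otherwise.}\end{cases}
\]
On $\mathcal G$, each of the two parts of $f$ has the same row and column sums as the corresponding part of $P'$, up to an error of $\Lambda\eps$.

We shall modify $f$ so that it vanishes from layer $\Lambda$ to layer $1$ and satisfies
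\begin{equation}\label{eq:exact}
f(B',B')-f(A',A')=k.
\end{equation}
If $\omega_B<\delta^{-1/2}$, then $k=0$. In this case, fix any outcome in $\mathcal G$, and delete all the weight inside the sides and all the weight from layer $\Lambda$ to layer $1$.

Suppose instead that $\omega_B\ge\delta^{-1/2}$. For distinct ordered pairs $(u,v)$, the events $h(v)=h(u)+1$ are pairwise independent or disjoint. So, for $X\in\{A,B\}$, the total $f(X\setminus Z,X\setminus Z)$ has mean $\omega_X$ and variance at most $8\Lambda\omega_X/\delta$. Its squared deviation from $\omega_X$ is a sum of terms that each depend on at most four labels. By Lemma~\ref{lem:sample}(ii), the expectation of this squared deviation given $\mathcal G$ is at most
\[
8\Lambda\omega_X/\delta+2\Lambda^2\eps\,\omega_X^2\le\omega_B^2/(10\Lambda^2).
\]
We may therefore fix an outcome in $\mathcal G$ for which both totals are within $\omega_B/\Lambda$ of their means. After a cyclic shift of the labels, the weight inside the sides that goes from layer $\Lambda$ to layer $1$ is at most $3\omega_B/\Lambda$. Delete all the weight from layer $\Lambda$ to layer $1$. Multiplying the weights inside $B'$ by a suitable factor in $[1-10/\Lambda,1+10/\Lambda]$ now gives \eqref{eq:exact}.

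In either case, finally multiply the weights between the sides by $1-100/\Lambda$. Define the \emph{deficits}
\[
d^+(v)=1-\sum_uf_{vu},\qquad d^-(v)=1-\sum_uf_{uv}\qquad(v\in V').
\]
Since the edges between the sides carry at least $1/5$ of each row of $P'$, the deficits are non-negative. They are at most $200/\Lambda$, except that $d^+=1$ on layer $\Lambda$ and $d^-=1$ on layer $1$. By \eqref{eq:exact},
\begin{equation}\label{eq:deficits}
\sum_{v\in A'}d^+(v)=\sum_{v\in B'}d^-(v),\qquad\sum_{v\in B'}d^+(v)=\sum_{v\in A'}d^-(v).
\end{equation}

Distribute $d^+(v)$ over the sockets $y\in Y_+$, and $d^-(v)$ over the sockets $y\in Y_-$, in proportion to $K_{vy}$. We have $K(\{v\},Y_\pm)\ge q/2$, the row sums of $K$ are at most $2$, and each layer carries at most $3/\Lambda$ of any row of $K$. So the load on each socket is at most
\[
\frac2q\Bigl(\frac{400}{\Lambda}+\frac3\Lambda\Bigr)\le1.
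\]

It remains to round this fractional solution. Form a flow problem with a node $v^+$ of supply $1$ and a node $v^-$ of demand $1$ for each $v\in V'$, a node for each socket, and two further nodes $z_1$ and $z_2$. The arcs, all of capacity $1$, are:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $u^+\to v^-$ whenever $f_{uv}>0$;
\item $v^+\to y$ for $y\in Y_+$, and $y\to v^-$ for $y\in Y_-$, whenever $W_{vy}>0$;
\item arcs from $Y_+\cap B$ to $z_1$, and from $z_1$ to $Y_-\cap A$;
\item arcs from $Y_+\cap A$ to $z_2$, and from $z_2$ to $Y_-\cap B$.
\end{enumerate}
The weights $f$ and the distributed deficits form a feasible flow, since \eqref{eq:deficits} gives conservation at $z_1$ and $z_2$. Hence there is an integral feasible flow.

Its arcs of type (a) each go from one layer to the next, and none goes from layer $\Lambda$ to layer $1$. They therefore form a spanning linear forest of $\Gamma-Z$. Its arcs of type (b) join the ends of this forest to distinct sockets. Conservation at $z_1$ and $z_2$ shows that the forest is balanced. By Lemma~\ref{lem:absorber}, $\Gamma$ is Hamiltonian. \qed

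\end{document}
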